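\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,stmaryrd}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem*{theoremu}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem*{definitionu}{Definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\newcommand{\A}{\mathbb A}
\renewcommand{\P}{\mathbb P}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\Ql}{\overline{\mathbb Q}_\ell}
\newcommand{\Fp}{\overline{\mathbb F}_p}
\newcommand{\lser}[1]{(\!(#1)\!)}
\newcommand{\pow}[1]{\llbracket #1\rrbracket}
\newcommand{\cur}[1]{\mathcal{#1}}
\newcommand{\rig}{\mathrm{rig}}
\newcommand{\ek}{\cur{E}_K}
\newcommand{\ekd}{\cur{E}_K^\dagger}
\newcommand{\pn}{(\varphi,\nabla)}
\DeclareMathOperator{\Spec}{Spec}
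\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Sing}{Sing}

\title[A good reduction criterion for motives]{A N\'eron--Ogg--Shafarevich criterion for motives over Laurent series fields of positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X$ be a smooth projective variety over $k\lser t$, where $k$ is any field of characteristic $p$. We prove that $H^i(X)$ is unramified if and only if it is the image, under an algebraic correspondence, of the cohomology of a variety with good reduction. The same holds for Chow motives. No extension of the base field and no hypothesis of semistable reduction is needed. For finite $k$ we deduce that the $\pn$-module $H^i_\rig(X/\ekd)$ over the bounded Robba ring is non-singular if and only if it is a quotient of a Tate twist of the cohomology of a variety with good reduction.
\end{abstract}

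\maketitle
\tableofcontents

\section*{Introduction}

Fix a field $k$ of characteristic $p>0$, and put $R=k\pow t$ and $F=k\lser t$. Say that a smooth projective $F$-variety has \emph{good reduction} if it is the generic fibre of a smooth projective $R$-scheme. For $\ell\neq p$, the $\ell$-adic cohomology of such a variety is unramified.

When $k$ is perfect there is a $p$-adic counterpart. Let $K=W(k)[1/p]$, let $\ekd$ be the bounded Robba ring over $K$, and let $S_K=W(k)\pow t[1/p]\subset\ekd$. Lazda and P\'al \cite{LP16} attach to each $F$-variety $X$ cohomology groups $H^i_\rig(X/\ekd)$. These are $\pn$-modules, that is, finite free modules with a connection and a horizontal Frobenius structure. In \cite{Laz16} Lazda proposes the following as the analogue, in equal characteristic, of being crystalline.

\begin{definitionu}
A $\pn$-module over $\ekd$ is \emph{non-singular} if it arises by extension of scalars from a $\pn$-module over $S_K$.
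\end{definitionu}

The cohomology of a variety with good reduction is non-singular, and one would like a converse. For abelian varieties this is the criterion of N\'eron--Ogg--Shafarevich \cite{ST68}, in the $p$-adic form of \cite{dJ98,LP16}. There are versions for $1$-motives \cite{Haa19} and, under a hypothesis of semistable reduction, for K3 surfaces \cite{LM18,CLL19}. On the other hand, a curve with unramified cohomology may have bad reduction. Oda \cite{Oda95} detected this using the unipotent fundamental group, and $p$-adic forms of his theorem are due to Andreatta--Iovita--Kim \cite{AIK15} and, over $F$, to Lazda \cite{Laz16}. In higher dimensions one cannot expect the fundamental group to suffice, in view of Friedman's degenerations of complex quintic surfaces with trivial monodromy \cite{Fri83}.

A curve with unramified $H^1$ does, however, share that $H^1$ with a variety of good reduction, namely its Jacobian. This suggests the form that a general criterion should take: \emph{unramified cohomology should come from some variety with good reduction}. In other words, the cohomological and the geometric notions of good reduction for a motive should agree. Langer and Simpson \cite{LS18} raise a related global question for local systems of geometric origin. The positive results that we know of rely on having a variety supplied in advance, such as an abelian variety, a K3 surface, or a moduli space of $\cur D$-elliptic sheaves \cite{LRS93}. We prove the criterion over $F$ for all varieties and in all degrees.

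\begin{theoremu}[\ref{main1}]
Let $X/F$ be smooth and projective. The following are equivalent.
\begin{enumerate}
\item The Galois representation $H^i(X_{\overline F},\Q_\ell)$ is unramified for some $\ell\neq p$.
\item There are a smooth projective $F$-variety $Y$ with good reduction, an integer $m$ and an algebraic cycle $\Gamma$ on $Y\times X$ such that
\[ \Gamma_*:H^{i+2m}(Y)(m)\rightarrow H^i(X)\]
is surjective in $\ell$-adic cohomology for every $\ell\neq p$, and in crystalline cohomology.
\end{enumerate}
The same holds for the part of $H^i(X)$ cut out by any idempotent correspondence.
\end{theoremu}

Over a local field this shows that non-singularity has exactly the geometric meaning one would hope for.

\begin{theoremu}[\ref{main2}]
Suppose that $k$ is finite, and let $X/F$ be smooth and projective. Then $H^i_\rig(X/\ekd)$ is non-singular if and only if it is a quotient of $H^{i+2m}_\rig(Y/\ekd)(m)$ for some $m$ and some $Y/F$ with good reduction.
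\end{theoremu}

The variety $Y$ comes from the cofactor formula $V^\vee\otimes\det V\cong\bigwedge^{n-1}V$. Suppose that $X$ is a fibre of a pencil $h:Z\to\P^1$, where $Z$ has good reduction, and that $X$ degenerates because it lies close to a singular fibre around which the local system of interest has no monodromy. We apply the formula to this local system, in the Tannakian category of perverse sheaves on $\Gm$ under convolution. The dual local system then reappears in a new pencil
\[ (z_1,\ldots,z_{n-1})\mapsto h(z_1)\cdots h(z_{n-1}).\]
Only the true singularities of the local system contribute to the determinant. As a result, for a suitable coordinate on $\P^1$, the fibre of the new pencil that corresponds to $X$ has good reduction. This is carried out in \S\S\ref{conv}--\ref{move}. The convolution category is due to Gabber and Loeser \cite{GL96}. Its determinants were studied by Loeser \cite{Loe96}, following Deligne and Laumon \cite{Lau87}, and Weissauer \cite{Wei08} used exterior convolution powers of a curve in its Jacobian to prove the Torelli theorem.

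The second task, in \S\S\ref{curves}--\ref{pencil}, is to construct such a pencil. Here there are two difficulties. A variety over $F$ is usually not defined over the function field of a curve, so $Z$ is not constant and its good reduction has to be arranged. Also, the alterations that replace resolution of singularities are wildly ramified, whereas we want $Y$ to have good reduction over $R$ itself. We pull back a log smooth alteration to a relative curve, and use Beilinson's singular support \cite{Bei16} to choose this curve with good reduction. Only unramified and purely inseparable extensions of $R$ are needed, and these can be undone. Finally, \S\ref{corr} produces the cycle $\Gamma$ and passes to the other cohomology theories by means of companions.

We do not show that $X$ and $Y$ are related by a splitting of Chow motives. Nor do we treat mixed characteristic, where \S\ref{pencil} has no analogue.

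\subsection*{Notations and conventions}

Varieties need not be connected, and cycles have rational coefficients. We fix a prime $\ell\neq p$ and an algebraic closure $\overline F$ of $F$. Unless stated otherwise, sheaves and representations have coefficients in $\Ql$, and $H^*(Y)$ is the cohomology of $Y$ over an algebraic closure of its base field. The absolute Galois group of a field $L$ is written $G_L$. A \emph{constituent} is an irreducible subquotient, and a \emph{perverse constituent} of a complex is a constituent of one of its perverse cohomology sheaves.

\section{Representations coming from good reduction}\label{good}

In this section we set up a notion of good reduction that ignores unramified and purely inseparable extensions, and show that nothing is lost by doing so.

Let $F_\infty\subset\overline F$ be the perfect closure of the maximal unramified extension of $F$. Thus $G_{F_\infty}$ is the inertia group of $F$. The valuation ring $R_\infty$ of $F_\infty$ is the union of the rings $k'\pow t^{1/p^e}$ with $k'/k$ finite and separable. It contains an algebraic closure $\kappa$ of $k$, which is also its residue field. Replacing $F$ by $k'\lser t$ for a finite extension $k'/k$, or by $F^{1/p}=k^{1/p}\lser{t^{1/p}}$, does not change $F_\infty$. We call these replacements \emph{harmless}.

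Call a subfield $L\subset F_\infty$ \emph{small} if it is the perfect closure of a finitely generated extension of $\Fp$. Any finite collection of varieties and morphisms over $F_\infty$ is defined over a small field. Tate twists are trivial over such a field.

\begin{definition}\label{defgood}
Let $L$ be small. A representation $V$ of $G_L$ is \emph{good} if, after enlarging $L$, there is a smooth projective $L$-variety $Y$ such that
\begin{enumerate}
\item $Y_{F_\infty}$ is the generic fibre of a smooth projective $R_\infty$-scheme;
\item every constituent of $V$ is a constituent of $H^*(Y)$.
\end{enumerate}
If $F_0\subset F$ is a finitely generated field, a representation of $G_{F_0}$ is good if it is good over some small field containing $F_0$.
\end{definition}

Condition (2) persists when $L$ is enlarged. Good representations are stable under subquotients and extensions. They are stable under tensor products by the K\"unneth formula, and under duals by Poincar\'e duality.

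\begin{lemma}\label{descent}
Let $F_0\subset F$ be finitely generated and let $V$ be a good representation of $G_{F_0}$. After enlarging $F_0$ inside $F$, there is a smooth projective $F_0$-variety $Y_0$ such that $Y_0\otimes_{F_0}F$ has good reduction, and every constituent of $V$ under $G_{F_0\Fp}$ occurs in $H^*(Y_0)$.
\end{lemma}

\begin{proof}
Take $L$ and $Y$ as in Definition \ref{defgood}. The model of $Y_{F_\infty}$ is defined over some $k'\pow t^{1/p^e}$ with $k'/k$ finite and separable. The relative Frobenius $Y\to Y^{(p^e)}$ induces an isomorphism on cohomology, so we may replace $Y$ by $Y^{(p^e)}$ and assume that $e=0$. Let $Y'$ be the generic fibre of this model over $k'\lser t$.

After enlarging $k'$ and $F_0$, there is a finite separable extension $F_0'/F_0$ with $F_0'\otimes_{F_0}F=k'\lser t$, and a descent $Y_0$ of $Y'$ to $F_0'$. We may also assume that the perfect closure $L'$ of $F_0'\Fp$ contains $L$, and that $Y_0$ and $Y$ become isomorphic over $L'$.

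Now regard $Y_0$ as an $F_0$-variety. It has good reduction over $F$, because $k'\pow t$ is finite \'etale over $R$. Put $G=G_{F_0\Fp}$, which contains $G'=G_{L'}$ as an open subgroup. Then $H^*(Y_0)$ contains $\Ind_{G'}^GH^*(Y)$. The claim follows since induction is exact and $V$ embeds in $\Ind_{G'}^GV$.
\end{proof}

\section{The cofactor formula for multiplicative convolution}\label{conv}

Fix a small field $L$. The aim of this section is to find the dual of a perverse sheaf on $\Gm$ inside one of its convolution powers.

Let $\cur D\subset D^b_c(\mathbb G_{m,L},\Ql)$ be the full subcategory of complexes on whose cohomology sheaves the geometric inertia groups at $0$ and $\infty$ act unipotently. Let $\cur P\subset\cur D$ consist of the perverse sheaves. For $A\in\cur D$, write $\Sing(A)\subset\overline L{}^\times$ for the finite set where some cohomology sheaf is not lisse. Away from $\Sing(A)$, the perverse constituents of $A$ are shifts of lisse subquotients of its cohomology sheaves. The convolution $A*B$ is the direct image with compact supports of $A\boxtimes B$ under multiplication.

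\begin{lemma}\label{sing}
If $A,B\in\cur D$, then $A*B\in\cur D$ and $\Sing(A*B)\subset\Sing(A)\cdot\Sing(B)$.
\end{lemma}

\begin{proof}
We may work over $\overline L$. Let $\overline G$ be the blow-up of $\P^1_x\times\P^1_y$ at $(0,\infty)$ and $(\infty,0)$, and let $j:\Gm^2\to\overline G$ be the inclusion. Then $w=xy:\overline G\to\P^1$ is a proper semistable curve, smooth over $\Gm$. The complement of $\Gm^2$ consists of the fibres over $0$ and $\infty$ and two disjoint sections. The complex $A*B$ is the restriction to $\Gm$ of $Rw_*j_!(A\boxtimes B)$.

Let $z$ be a point of $\overline G$ with $w(z)\notin\Sing(A)\cdot\Sing(B)$; we allow $w(z)=0,\infty$. By symmetry we may assume that $x(z)\notin\Sing(A)$. Pass to the strict localisation at $z$. There $x^*A$ is, over $\Gm^2$, an iterated extension of shifts of the constant sheaf. Hence $j_!(A\boxtimes B)$ is an iterated extension of shifts of $j_!y^*B$ if $y(z)\in\Gm$, and of $j_!\Ql$ if $y(z)\in\{0,\infty\}$.

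Each of these is locally acyclic for $w$ at $z$ if $w(z)\in\Gm$, and inertia acts trivially on the cohomology of the stalk of its nearby cycles at $z$ if $w(z)\in\{0,\infty\}$. For the first this is because $(w,y)$ are local coordinates at $z$, and for the second it follows from the description of $w$ above. Proper base change now gives both assertions.
\end{proof}

Fix a Kummer sheaf $\cur L$ on $\Gm$ of finite order $d>1$ prime to $p$, and put
\[ \omega(A)=R\Gamma_c(\mathbb G_{m,\overline L},A\otimes\cur L).\]
For $A\in\cur D$, the inertia groups at $0$ and $\infty$ have no cohomology with coefficients in $A\otimes\cur L$. So supports may be forgotten, and $\omega$ is $t$-exact by Artin vanishing. The K\"unneth formula gives $\omega(A*B)=\omega(A)\otimes\omega(B)$. For $A\in\cur P$, the Grothendieck--Ogg--Shafarevich formula shows that the representation $\omega(A)$ of $G_L$ has dimension $\chi(A):=\chi(\mathbb G_{m,\overline L},A)$.

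Let $\overline{\cur P}$ be the quotient of $\cur P$ by the Serre subcategory of objects with $\chi=0$. Convolution makes it a symmetric monoidal abelian category, on which $\omega$ is a faithful exact tensor functor. Its simple objects are the simple perverse sheaves with $\chi>0$.

Gabber and Loeser prove that over $\overline L$ the quotient category is rigid, the dual of $A$ being $A^\vee=[x\mapsto 1/x]^*\mathbb DA$, where $\mathbb D$ is Verdier duality \cite[\S3.7]{GL96}; see also \cite[Chapter 2]{Kat12}. The evaluation and coevaluation maps are defined over $L$ by adjunction, and the identities between them can be checked over $\overline L$. Thus $\overline{\cur P}$ is Tannakian, with fibre functor $\omega$.

\begin{proposition}\label{cofactor}
Let $Q\in\cur D$, and let $N$ be a perverse constituent of $Q$ with $n=\chi(N)\geq2$. There are an element $\sigma\in L^\times$ and a character $\varepsilon$ of $G_L$ such that
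\begin{enumerate}
\item $\sigma$ is a product of $n$ elements of $\Sing(N)$, repetitions allowed;
\item $\varepsilon\otimes\cur L_\sigma\cong\det\omega(N)$;
\item $[x\mapsto\sigma/x]^*\mathbb DN\otimes\varepsilon$ is a perverse constituent of $Q^{*(n-1)}$.
\end{enumerate}
\end{proposition}

\begin{proof}
The object $\bigwedge^nN$ of $\overline{\cur P}$ has dimension one. It is therefore represented by a perverse constituent $E$ of $N^{*n}$ with $\chi(E)=1$. The constituents of $E$ over $\overline L$ are conjugate to one another, so they have the same Euler characteristic. Hence $E$ is geometrically simple.

We claim that $E$ is supported at a point. If not, then over $\overline L$ it is the restriction of $\cur G[1]$, where $\cur G$ is the middle extension to $\P^1$ of an irreducible local system. This local system is non-constant since $\chi(E)\neq0$, so $\chi(\P^1,\cur G)=-\dim H^1(\P^1,\cur G)\leq0$. But the stalks $\cur G_0$ and $\cur G_\infty$ are non-zero by unipotence, and so
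\[ \chi(\P^1,\cur G)=-1+\dim\cur G_0+\dim\cur G_\infty\geq1.\]
This contradiction proves the claim. Thus $E$ is a character $\varepsilon$ placed at a point $\sigma\in L^\times$. Lemma \ref{sing} gives (1), and applying $\omega$ gives (2).

In $\overline{\cur P}$, as in any Tannakian category, we have $\bigwedge^{n-1}N\cong N^\vee*\bigwedge^nN$. The right hand side is the simple perverse sheaf in (3), which is therefore a constituent of $N^{*(n-1)}$. The perverse filtration of $Q$ yields a spectral sequence in $\overline{\cur P}$ from $(\bigoplus_j{}^p\!H^jQ)^{*(n-1)}$ to the perverse cohomology of $Q^{*(n-1)}$. It degenerates, because both ends have the same total dimension under $\omega$. This proves (3).
\end{proof}

\section{Moving a singular fibre}\label{move}

We can now prove the criterion for a fibre of a pencil whose total space has good reduction. Write $x\mapsto\bar x$ for the reduction map $\P^1(\overline F)\to\P^1(\kappa)$.

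\begin{theorem}\label{moving}
Let $\cur Z$ be a smooth projective $R_\infty$-scheme, and $h:\cur Z\to\P^1_{R_\infty}$ a morphism whose special fibre is smooth over a dense open subset of $\P^1_\kappa$. Let $h:Z\to\P^1_L$ be a descent of its generic fibre to a small field. Let $U\subset\P^1_L$ be open, $c\in U(L)$, and $\cur N$ a lisse sheaf on $U$. Suppose that
\begin{enumerate}
\item $U$ contains every point $x\in\P^1(\overline L)$ with $\bar x=\bar c$;
\item on a dense open subset of $U$, the sheaf $\cur N$ is a subquotient of $R^ih_*\Ql$.
\end{enumerate}
Then the representation $\cur N_c$ of $G_L$ is good.
\end{theorem}

The point is that $\bar c$ may be a critical value of the special fibre of $h$. Choose a finite set $\Delta\subset\P^1(\kappa)$ containing $\bar c$ and all these critical values. The image of the non-smooth locus of $h$ is closed, so $h$ is smooth over every point whose reduction lies outside $\Delta$. We first construct the varieties that will replace the fibre over $c$.

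\begin{lemma}\label{toric}
Suppose that $\Delta\subset\kappa^\times$. Let $\nu\geq1$, and let $y\in L\cap R_\infty^\times$ be such that $\bar y$ is not a product of $\nu$ elements of $\Delta$. Then the compactly supported cohomology of
\[ Y^\circ=\{(z_1,\ldots,z_\nu)\in h^{-1}(\Gm)^\nu : h(z_1)\cdots h(z_\nu)=y\}\]
is good.
\end{lemma}

\begin{proof}
Let $H\subset\Gm^\nu$ be the subtorus $x_1\cdots x_\nu=1$. Choose a smooth projective toric compactification $\overline H$ of $H$ over $\F_p$ to which the map $H\to(\P^1)^\nu$ extends. Over $R_\infty$, compose this map with multiplication by $y$ in the first coordinate. For each orbit closure $O\subset\overline H$, form the projective $R_\infty$-scheme
\[ \cur Y_O=\cur Z^\nu\times_{(\P^1)^\nu}O.\]
We claim that it is smooth. As $O$ is smooth and $\cur Y_O$ is proper, it suffices to show that on the special fibre the two maps to $(\P^1)^\nu$ are transversal.

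Let $(z,o)$ be a $\kappa$-point of $\cur Y_O$ lying over $(x_1,\ldots,x_\nu)$, and put $J=\{j:x_j\in\Delta\}$. This is a proper subset of $\{1,\ldots,\nu\}$. Indeed, if $o\in H$ this is the hypothesis on $\bar y$, and if $o\notin H$ then some $x_j$ is $0$ or $\infty$. The projection $H\to\Gm^J$ is therefore smooth. By equivariance, $T_oO$ surjects onto $\bigoplus_{j\in J}T_{x_j}\P^1$. For $j\notin J$ the map $h$ is smooth at $z_j$, so the image of $T_z\cur Z_\kappa^\nu$ contains $T_{x_j}\P^1$. This proves the claim.

The variety $Y^\circ$ is the part of the generic fibre of $\cur Y_{\overline H}$ lying over the open orbit. By excision and induction on the dimension of the orbit, the part lying over any orbit has good compactly supported cohomology.
\end{proof}

\begin{proof}[Proof of Theorem \ref{moving}]
Enlarging $L$ and passing to constituents, we may assume that $\cur N$ is irreducible and remains so over every larger small field. Let $\overline{\cur N}$ be its middle extension to $\P^1_L$. This is lisse on $U$ and wherever $h$ is smooth. So all its singular points reduce into $\Delta\setminus\{\bar c\}$.

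Suppose first that $\cur N$ is geometrically constant. Choose $\alpha\in\P^1(\kappa)\setminus\Delta$, viewed as a point of $\P^1(R_\infty)$, and enlarge $L$ to contain it. Then $\cur N_c\cong\overline{\cur N}_\alpha$ is a subquotient of $H^i(h^{-1}(\alpha))$, which is good.

Otherwise $\cur N$ has no constant geometric constituent. Put
\[ n=2\operatorname{rank}\cur N+\dim H^1(\P^1_{\overline L},\overline{\cur N})\geq 2.\]
This is the Euler characteristic of $\overline{\cur N}[1]$ on the complement of any two points at which $\overline{\cur N}$ is lisse. We claim that there is a coordinate on $\P^1_\kappa$ for which $\Delta\subset\kappa^\times$ and
\begin{equation}\label{indep}
\prod_{s\in\Delta}s^{m_s}\neq1\quad\text{for all non-zero }(m_s)\in\Z^\Delta\text{ with }|m_s|\leq n.
\end{equation}
Start from a coordinate $\xi$ that is finite on $\Delta$, and take $(\xi-\alpha)/(\xi-\beta)$. The product in \eqref{indep} is then $\rho(\alpha)/\rho(\beta)$, where $\rho(v)=\prod_s(\xi(s)-v)^{m_s}$ is a non-constant rational function. There are finitely many $(m_s)$, so general $\alpha,\beta\in\kappa$ will do. We enlarge $L$ to contain them, and use this coordinate from now on.

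Let $Q$ and $N$ be the restrictions of $Rh_*\Ql$ and $\overline{\cur N}[1]$ to $\Gm$. Since $h$ is smooth over $0$ and $\infty$ we have $Q\in\cur D$, and $N$ is a perverse constituent of $Q$ with $\chi(N)=n$. Let $\sigma$ and $\varepsilon$ be given by Proposition \ref{cofactor}. Then $\sigma$ is a unit, and
\[ \bar\sigma=\prod_{s\in\Delta}s^{a_s},\qquad a_s\geq0,\quad \sum_s a_s=n,\quad a_{\bar c}=0.\]
Put $y=\sigma/c$. Suppose that $\bar y=\prod_ss^{b_s}$ with $b_s\geq0$ and $\sum_sb_s=n-1$. Comparing the two products gives a relation with exponents of absolute value at most $n$, in which $\bar c$ has the non-zero exponent $b_{\bar c}+1$. This contradicts \eqref{indep}. Hence $\bar y$ is not a product of $n-1$ elements of $\Delta$.

All points of $\Sing(Q)$ reduce into $\Delta$, so Lemma \ref{sing} shows that $y\notin\Sing(Q^{*(n-1)})$. We may therefore take stalks at $y$ in Proposition \ref{cofactor}(3). We find that $\cur N_c^\vee\otimes\varepsilon$ is a subquotient of $H^*_c(Y^\circ)$, where $Y^\circ$ is as in Lemma \ref{toric} with $\nu=n-1$. Thus $\cur N_c^\vee\otimes\varepsilon$ is good.

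It remains to see that $\varepsilon=\det\omega(N)\otimes\cur L_\sigma^{-1}$ is good. The character $\cur L_\sigma$ is good because $x^d=\sigma$ defines a finite \'etale $R_\infty$-scheme. By $t$-exactness, $\omega(N)$ is a subquotient of $H^*_c(h^{-1}(\Gm),h^*\cur L)$. This is a summand of the cohomology of the pull-back of $Z$ along the $d$th power map of $\P^1$. The corresponding pull-back of $\cur Z$ is smooth over $R_\infty$, since $h$ is smooth over $0$ and $\infty$. So $\omega(N)$ is good, and hence so are $\varepsilon$ and $\cur N_c$.
\end{proof}

\section{Curves with good reduction}\label{curves}

To apply Theorem \ref{moving} we will need a relative curve over $R$, through a given point, on which a given wildly ramified cover has good reduction. The two lemmas in this section will provide it.

Let $P=\P^N_k$, and let $\Sigma\subset T^*P$ be a closed conical subset of dimension $N$ containing the zero section. Call a tuple $(q_1,\ldots,q_m)$ of quadratic forms \emph{$\Sigma$-transversal} if, at each common geometric zero, no non-trivial linear combination of the $dq_j$ lies in $\Sigma$. The zero locus is then smooth of codimension $m$. It is transversal to every smooth locally closed subvariety whose conormal bundle lies in $\Sigma$.

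By Beilinson's theorem \cite[Theorem 1.3]{Bei16}, a constructible $\F_\ell$-sheaf $\cur F$ on $P$ has a singular support $SS(\cur F)\subset T^*P$, which is closed, conical and of pure dimension $N$. We need the following case of its defining property. Let $p_1:\cur Q\to P$ and $p_2:\cur Q\to T$ be smooth morphisms of smooth varieties. Suppose that an equality of covectors $p_1^*\xi=p_2^*\tau$ with $\xi\in SS(\cur F)$ always forces $\tau=0$. Then $p_2$ is locally acyclic for $p_1^*\cur F$.

\begin{lemma}\label{bertini}
The $\Sigma$-transversal $m$-tuples form an open subset $T$ of the affine space of all $m$-tuples. Moreover:
\begin{enumerate}
\item if $b\in P(k)$ and $\Sigma_b$ lies in a linear subspace of dimension $N-m$, then a general tuple vanishing at $b$ belongs to $T$;
\item if $SS(\cur F)\subset\Sigma$, then the Euler characteristic of $\cur F$ on the zero locus is the same for all geometric points of $T$.
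\end{enumerate}
\end{lemma}

\begin{proof}
Consider the triples $(x,\lambda,q)$, with $x\in P$ and $\lambda\in\P^{m-1}$, such that $q(x)=0$ and $\sum\lambda_jdq_j(x)\in\Sigma$. They form a closed set, proper over the space of tuples, whose image is the complement of $T$. So $T$ is open.

Let $\delta$ be the dimension of the space of tuples vanishing at $b$. Quadrics through $b$ realise every $1$-jet at any point $x\neq b$. So the triples with $q(b)=0$ and $x\neq b$ form a set of dimension at most
\[ \dim\Sigma+(m-1)+(\delta-m-N)=\delta-1.\]
At $b$ the $dq_j$ are arbitrary, and for general $q$ they are independent modulo the given subspace. This proves (1).

For (2), let $\cur Q\subset P\times T$ be the universal zero locus. Both projections are smooth. If $p_1^*\xi=p_2^*\tau$ with $\xi\in\Sigma$, then $\xi$ vanishes on the tangent space to the fibre of $p_2$. It is thus a linear combination of the $dq_j$, so $\xi=0$ and $\tau=0$. Hence the proper morphism $p_2$ is locally acyclic for $p_1^*\cur F$, and the sheaves $R^jp_{2*}p_1^*\cur F$ are locally constant on the connected variety $T$.
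\end{proof}

\begin{lemma}\label{euler}
Let $C$ be a normal, flat, projective relative curve over $R$ with smooth generic fibre. Let $\partial C$ be an effective Cartier divisor on $C$, finite over $R$, whose complement $C^\circ$ is smooth over $R$. Suppose that the two geometric fibres of $C^\circ$ have the same Euler characteristic. Then $C$ is smooth over $R$, and the reduction map $\partial C(\overline F)\to\partial C(\kappa)$ is bijective.
\end{lemma}

\begin{proof}
The curve $C_\kappa$ is Cohen--Macaulay and generically smooth, hence reduced. For $x\in\partial C(\kappa)$, let $\delta_x$ be its $\delta$-invariant and $b_x$ its number of branches, so that $\delta_x\geq b_x-1$. Let $r_x$ be the number of points of $\partial C(\overline F)$ reducing to $x$. We have $r_x\geq1$ since $\partial C$ is flat over $R$. Writing $\gamma$ for the common value of $\chi(\cur O)$ on the two fibres, we have
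\[ \chi(C^\circ_{\overline F})=2\gamma-\sum_xr_x,\qquad \chi(C^\circ_\kappa)=2\gamma+\sum_x(2\delta_x-b_x).\]
Therefore
\[ 0=\sum_x(2\delta_x-b_x+r_x)\geq\sum_x(\delta_x+r_x-1),\]
which forces $\delta_x=0$ and $r_x=1$ for every $x$.
\end{proof}

\section{Placing a variety in a pencil}\label{pencil}

This section is devoted to the $\ell$-adic form of the criterion.

\begin{theorem}\label{ladic}
Let $F_0\subset F$ be a finitely generated field and $X_0/F_0$ a smooth projective variety. Let $M$ be a subquotient of the $G_{F_0}$-representation $H^i(X_0)$ on which the inertia group of $F$ acts trivially. Then $M$ is good.
\end{theorem}

We use two results from logarithmic geometry.
\begin{itemize}
\item Let $\cur X\to S$ be a dominant morphism of integral projective varieties. Then there are projective alterations $\cur X'\to\cur X$ and $S'\to S$ with regular sources, and strict normal crossings divisors $\partial\cur X'$ and $\partial S'$, such that $\cur X\to S$ lifts to a log smooth morphism $(\cur X',\partial\cur X')\to(S',\partial S')$. See \cite[Theorem 3.5]{IT14} or \cite[Theorem 1.2.9]{Tem17}, which build on work of de Jong and Gabber.
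\item A quasi-compact log regular scheme has a log blow-up that is regular, or equivalently has free characteristic monoids \cite[\S5]{Niz06}.
\end{itemize}
Note also that a scheme which is log smooth over a base with trivial log structure, and which has free characteristic monoids, is smooth. This is immediate from a chart.

\begin{proof}[Proof of Theorem \ref{ladic}]
We are free to make harmless replacements of $F$, to enlarge $F_0$, and to pass to constituents of $M$. We may therefore assume that $X_0\otimes F_\infty$ is connected. Put $X=X_0\otimes F$.

\smallskip\noindent\emph{Step 1: an alteration.}
Spread $X_0\to\Spec F_0$ out to a morphism $\cur X\to S$ of integral projective $\F_p$-varieties, and choose $\cur X'\to S'$ as above. Let $S^\circ\subset S$ be a smooth dense open subset over which $\cur X$ is smooth. Then $M$ defines a lisse sheaf $\cur M$ on $S^\circ$, which is a subquotient of the $i$th direct image from $\cur X$.

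Let $F'$ be a compositum of $F$ with the function field of $S'$, and $R'$ its ring of integers. Replacing $F$ by some $F^{1/p^e}$, we may assume that $F'/F$ is separable. Every finite separable extension of the henselian discretely valued field $F\otimes_k\kappa$ is given by an Eisenstein polynomial. So after a finite extension of $k$ we have $R'=k\pow u$, with $t=\phi(u)$ for a power series $\phi$ with non-zero derivative. By Hensel's lemma, $t$ is the value of any sufficiently long truncation of $\phi$ at another uniformiser. We may therefore assume that $\phi$ is a polynomial.

The point $\Spec F'\to S'$ lands at the generic point, and it extends to $\Spec R'$ by properness. The map $\cur X'\times_{S'}\Spec F'\to X$ is surjective, since its image is closed of dimension $\dim X$ and $X$ is irreducible.

\smallskip\noindent\emph{Step 2: spreading out.}
Regard $R$ as a $k[s]$-algebra via $s\mapsto t$. By N\'eron--Popescu desingularisation \cite{Pop86}, $\Spec R$ is a cofiltered limit of affine schemes $B$ smooth over $\A^1=\Spec k[s]$. Write $a:\Spec R\to B$ for the projection and $b\in B(k)$ for the image of the closed point. Put $D=\{s=0\}$ and $B^\circ=B\setminus D$. We may take $B$ and $D$ to be connected.

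The ring $R'$ is a direct factor of the finite $R$-algebra $R[u]/(\phi(u)-t)$. Going far enough in the limit, we therefore obtain the following.
\begin{enumerate}
\item[(a)] An open and closed subscheme $B'$ of $B\times_{\A^1,\phi}\A^1$, whose pull-back along $a$ is $\Spec R'$, such that $V:=B'\times_BB^\circ$ is finite \'etale over $B^\circ$.
\item[(b)] Morphisms $B^\circ\to S^\circ$ and $B'\to S'$ inducing the given points. They are compatible on $V$, and $V$ maps into $S'\setminus\partial S'$.
\item[(c)] The map $\cur X'\times_{S'}V\to\cur X\times_SB^\circ$ is surjective.
\end{enumerate}
We can also arrange that
\begin{enumerate}
\item[(d)] the pull-back of $\cur M$ to $B^\circ$ extends to a lisse sheaf on $B$, again denoted $\cur M$.
\end{enumerate}
Indeed, choose a lattice in $\cur M$. Its reduction modulo $\ell$ is unramified over $F$, so it extends to a finite \'etale scheme over $B$ once we go far enough in the limit. Let $B^{\mathrm{sh}}$ be the strict localisation at $b$. The monodromy of $\cur M$ on $B^{\mathrm{sh}}\setminus D$ is then pro-$\ell$. By Abhyankar's lemma it factors through the group $\Z_\ell(1)$ given by the roots of $s$. The inertia group of $F$ surjects onto this group, since $a^*s=t$. So the monodromy is trivial, and (d) follows from purity of the branch locus.

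\smallskip\noindent\emph{Step 3: a curve through $a$.}
Let $r=\dim B$. Embed $B$ as a closed subvariety of $\A^N=\{z_0\neq0\}\subset P=\P^N_k$, with $s=z_1/z_0$, and let $\overline B$ be its closure. Let $\overline V$ be the closure of the image of $V$ in $\overline B\times_{\F_p}S'$. The proper map $\overline V\to\overline B$ is finite outside a closed subset $\Xi\subset\overline B$ of dimension at most $r-2$. By (b) we may take $\Xi$ disjoint from $B$.

Let $\cur F$ be the direct image with compact supports of $\F_\ell$ under $V\to P$. Let $\Sigma$ be the union of $SS(\cur F)$, the zero section, and the closures of the conormal bundles of $B$ and $D$ in $P$. By (a), the restriction of $\cur F$ to $\A^N$ is the direct image from $B$ of a summand of a sheaf pulled back along the smooth map $s$. The bounds for singular support under smooth pull-back and closed immersions \cite[\S2]{Bei16} then show that $\Sigma_b$ is the conormal space of $D$ at $b$. This has dimension $N-(r-1)$.

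After a finite extension of $k$, choose general quadrics $q_1,\ldots,q_r$ through $b$. By Lemma \ref{bertini}(1), applied to $\Sigma$ and also to the union of the zero section with the closure of the conormal bundle of $B$, we may assume the following.
\begin{itemize}
\item The tuple $(q_1,\ldots,q_{r-1})$ is $\Sigma$-transversal, and its zero locus misses $\Xi$.
\item The zero locus of $(q_1,\ldots,q_r)$ misses $\overline B\setminus B$ and meets $B$ transversally.
\end{itemize}
Here the two avoidance statements hold for dimension reasons, since quadrics through $b$ have no other base point. Regard $a$ as a point of $\A^N(R)$, and define $\Lambda\subset\overline B_R$ by the equations
\[ q_j-q_j(a)z_0^2=0,\qquad 1\leq j\leq r-1.\]
Then $\Lambda$ contains the section $a$. Its equations reduce to the $q_j$, so they are $\Sigma$-transversal on both fibres. Hence $\Lambda\cap B_R$ is a smooth relative curve over $R$, and so is
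\[ C^\circ=V_R\times_{\overline B_R}\Lambda.\]
By Lemma \ref{bertini}(2), the two geometric fibres of $C^\circ$ have the same Euler characteristic. The special fibre of $\Lambda$ meets $D$ transversally, and its intersection with $\overline B\setminus B$ is disjoint from the ample divisor $q_r=0$. So $\Lambda\cap\{z_0z_1=0\}$ is finite over $R$.

From here on we do not use that $a^*s$ is a uniformiser, and we may base change all these data along harmless replacements. Let $C$ be the normalisation of $\Lambda$ in $C^\circ$, and $\partial C$ the divisor $z_0z_1=0$ on it, whose complement is $C^\circ$. If we first replace $F$ by $F^{1/p^e}$ for large $e$, then the generic fibre of $C$ is smooth and its boundary points are separable over $F$. Lemma \ref{euler} now shows that $C$ is smooth over $R$, and that inertia fixes the boundary points. After a further finite extension of $k$, the reduced boundary is a disjoint union of sections.

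Finally, $\Lambda$ misses $\Xi_R$, so $\overline V_R\times_{\overline B_R}\Lambda$ is finite over $\Lambda$. The map from $C^\circ$ to this scheme therefore extends to $C$. In particular $C^\circ\to S'$ extends to a morphism $C\to S'$.

\smallskip\noindent\emph{Step 4: the total space.}
By (b), this is a morphism of log schemes $(C,\partial C)\to(S',\partial S')$. Pull back $(\cur X',\partial\cur X')$ along it, in the category of fine and saturated log schemes. The result is projective and log smooth over $(C,\partial C)$. It is therefore log smooth over $R$ with the trivial log structure, and in particular log regular. Let $\cur Z$ be a log blow-up of it with free characteristic monoids. Then $\cur Z$ is smooth and projective over $R$, and $\cur Z\to C$ is smooth over $C^\circ$. By (c), the map
\begin{equation}\label{surj}
\cur Z\times_CC^\circ\rightarrow\cur X\times_S(\Lambda\cap B^\circ_R)
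\end{equation}
is surjective.

\smallskip\noindent\emph{Step 5: the pencil.}
Extending $k$ if necessary, choose a quadric $q_0$ over $k$ with no zero in common with $q_r$ on $\Lambda_k$. Then $\psi=q_r/q_0:\Lambda\to\P^1_R$ is a finite morphism. Let $\cur U\subset\P^1_R$ be the largest open subset whose preimage lies in $B_R$ and is \'etale over it. By the choice of $q_r$, it contains the point $0$ of the special fibre. So it contains every point reducing to $0$, among them $c=\psi(a)$.

Let $h$ be the composite $\cur Z\to C\to\Lambda\to\P^1_R$. It is smooth over the complement in $\cur U$ of the image of $\partial C$, and this complement is dense in both fibres. Descend all the generic fibres to a small field $L\supset F_0$. Let $U\subset\P^1_L$ be the open set given by $\cur U$, and put $\cur N=\psi_*\cur M$. This is lisse on $U$ by (d), since lisseness can be tested after extending the base field.

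Pull-back along a surjective morphism of smooth projective varieties is injective on cohomology. So \eqref{surj} shows that $\cur N$ is generically a subquotient of $R^ih_*\Ql$. By Theorem \ref{moving}, $\cur N_c$ is good. It has $\cur M_a=M$ as a direct summand, so $M$ is good.
\end{proof}

\section{Correspondences and the \texorpdfstring{$p$}{p}-adic criterion}\label{corr}

It remains to turn Theorem \ref{ladic} into a statement about algebraic cycles that holds in every cohomology theory.

Let $T$ be a smooth, geometrically connected, quasi-projective variety over a finite field, and let $\lambda$ be any prime. By a \emph{$\lambda$-adic local system} on $T$ we mean a lisse Weil $\overline\Q_\lambda$-sheaf if $\lambda\neq p$, and an overconvergent $F$-isocrystal with $\overline\Q_p$-coefficients if $\lambda=p$. The word \emph{geometric} means that the Frobenius structure is forgotten. For $\lambda=p$ we use rigid cohomology, with the six operations and theory of weights of \cite{AC18,Abe18}. We need the following facts, valid for all $\lambda$.
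\begin{enumerate}
\item[(i)] Let $f$ be a smooth projective morphism to $T$. After shrinking $T$ for $\lambda=p$, each $R^nf_*$ is a local system, pure of weight $n$, with Frobenius polynomials independent of $\lambda$ \cite{Del80,KM74}. The Leray spectral sequence of $f$ degenerates, by hard Lefschetz and \cite{Del68}.
\item[(ii)] Pure local systems are geometrically semisimple \cite[3.4.1]{Del80}, \cite[\S4.3]{AC18}. Their constituents are determined by their Frobenius polynomials, by the Chebotarev theorem and \cite[\S A.4]{Abe18}.
\item[(iii)] If $W^\circ$ is open in a smooth projective variety $W$ over a finite field, then the cokernel of $H^n(W)\to H^n(W^\circ)$ has weights greater than $n$ \cite{Del80,AC18}.
\item[(iv)] Fix an isomorphism $\overline\Q_\lambda\cong\Ql$. Every irreducible $\lambda$-adic local system on $T$ has an irreducible $\ell$-adic \emph{companion}, that is, one with the same Frobenius polynomials \cite{Dri12,AE19}. (One reduces to determinants of finite order by a constant twist.)
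\end{enumerate}

\begin{lemma}\label{companions}
Let $\cur A_\lambda,\cur B_\lambda$ and $\cur A_\ell,\cur B_\ell$ be direct sums of pure $\lambda$-adic and $\ell$-adic local systems on $T$ respectively, with matching Frobenius polynomials. If every geometric constituent of $\cur A_\ell$ occurs in $\cur B_\ell$, then every geometric constituent of $\cur A_\lambda$ occurs in $\cur B_\lambda$.
\end{lemma}

\begin{proof}
If two pure irreducible local systems share a geometric constituent, then by (ii) there is a non-zero geometric homomorphism between them. Taking it to be an eigenvector of Frobenius, we see that each is a constant twist of the other. So the hypothesis says that every constituent of $\cur A_\ell$ is a constant twist of a constituent of $\cur B_\ell$. By (ii) and (iv), taking companions matches up the constituents for $\lambda$ and $\ell$, and respects constant twists. The same statement therefore holds for $\lambda$.
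\end{proof}

\begin{lemma}\label{fixedpart}
Let $f:\cur X\to T$ and $g:\cur Y\to T$ be smooth and projective of pure relative dimension. There are a smooth projective variety $W$ over the finite field and a cycle $\Gamma$ on $(W\times\cur Y)\times_T\cur X$ with the following property. For every $\lambda$, the image of
\[ \Gamma_*:H^*(W)\otimes R^*g_*\rightarrow R^*f_*\]
contains the image of every geometric homomorphism $R^*g_*\to R^*f_*$.
\end{lemma}

\begin{proof}
Put $\cur Q=\cur Y\times_T\cur X$, with structure map $\theta$ to $T$. By \cite{dJ96} there is an alteration $\pi:W^\circ\to\cur Q$ with $W^\circ$ open and dense in a smooth projective variety $W$. As in Deligne's theorem of the fixed part, consider the composite
\[ \gamma:H^n(W)\rightarrow H^n(W^\circ)\xrightarrow{\pi_*}H^n(\cur Q)\rightarrow H^0(T,R^n\theta_*)\]
on geometric cohomology. The second map is surjective, because $\pi_*\pi^*$ is multiplication by the degree on each component. The third is surjective by (i). The target is pure of weight $n$, so $\gamma$ is surjective by (iii).

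By the K\"unneth formula and Poincar\'e duality, the sum over $n$ of the targets is the space of geometric homomorphisms $R^*g_*\to R^*f_*$. Let $\Gamma$ be the graph of $\pi$. It is closed in $W\times\cur Q$ since $\pi$ is proper, and it acts by $\alpha\otimes\beta\mapsto\pm\gamma(\alpha)(\beta)$. The lemma follows.
\end{proof}

We can now prove the main theorem. Crystalline cohomology of $F$-varieties is taken over a Cohen ring of $F$, with $p$ inverted. There is no loss in taking $X$ to be of pure dimension, since its components can be multiplied by projective spaces.

\begin{theorem}\label{main1}
Let $X/F$ be smooth and projective of pure dimension, and let $e$ be an idempotent in its ring of Chow correspondences of degree zero. The following are equivalent.
\begin{enumerate}
\item The representation $eH^i(X_{\overline F},\Q_\ell)$ is unramified for some $\ell\neq p$.
\item There are a smooth projective $F$-variety $Y$ with good reduction, an integer $m$ and a cycle $\Gamma$ on $Y\times X$ inducing a surjection
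\[ H^{i+2m}(Y)(m)\twoheadrightarrow eH^i(X)\]
in $\lambda$-adic cohomology for every $\lambda\neq p$, and in crystalline cohomology.
\end{enumerate}
\end{theorem}

\begin{proof}
Smooth and proper base change shows that (2) implies (1). Assume (1), and descend $X$ and $e$ to a finitely generated field $F_0\subset F$. By Theorem \ref{ladic}, the representation $eH^i(X)$ of $G_{F_0}$ is good. Enlarge $F_0$ and choose $Y_0$ as in Lemma \ref{descent}. Multiplying its components by projective spaces, we may take $Y_0$ to be of pure dimension $m$.

Let $T$ be a smooth affine model of $F_0$ over its field of constants. After shrinking $T$, the varieties $X$ and $Y_0$ spread out to smooth projective families $f:\cur X\to T$ and $g:\cur Y\to T$, and $e$ spreads out to an idempotent relative correspondence. For each $\lambda$ put
\[ \cur A_\lambda=eR^if_*,\qquad\cur B_\lambda=\bigoplus_jR^jg_*.\]
Their Frobenius polynomials are independent of $\lambda$; for $\cur A_\lambda$ this is \cite[Theorem 2]{KM74}. By the choice of $Y_0$, every geometric constituent of $\cur A_\ell$ occurs in $\cur B_\ell$. Lemma \ref{companions} gives the same for all $\lambda$. By geometric semisimplicity, $\cur A_\lambda$ is the sum of the images of the geometric homomorphisms $\cur B_\lambda\to\cur A_\lambda$.

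Take $W$ and $\Gamma$ from Lemma \ref{fixedpart}, and replace $\Gamma$ by $e\circ\Gamma$. It lowers degrees by $2m$, and for every $\lambda$ it maps the relative cohomology of $W\times\cur Y$ in degree $i+2m$ onto $\cur A_\lambda$. The variety $Y=W_F\times(Y_0)_F$ has good reduction, since $W$ is defined over a finite subfield of $F$. Pulling back along $\Spec F\to T$ proves (2) for $\lambda\neq p$.

For $\lambda=p$ we have shown, in particular, that $\Gamma$ induces a surjection on the crystalline cohomology of the fibres over a closed point of $T$. Now $\Gamma$ also acts on the crystalline direct images of our families. These are convergent $F$-isocrystals on $T$, compatible with base change \cite[\S3]{Ogu84}. A morphism of such objects that is surjective at one closed point is surjective. Pulling back to $\Spec F$ completes the proof.
\end{proof}

Finally, suppose that $k$ is finite. Let $\cur R_K$ be the Robba ring and $\ek$ the $p$-adic completion of $\ekd$. By Dwork's trick and Kedlaya's descent theorem \cite{Ked00}, a $\pn$-module $M$ over $\ekd$ is non-singular if and only if $M\otimes\cur R_K$ has a basis of horizontal sections; see also \cite[Chapter 5]{LP16}. Equivalently, the Weil--Deligne representation attached to $M$ is unramified. In particular, non-singularity passes to quotients.

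\begin{theorem}\label{main2}
Let $k$ be finite and let $X/F$ be smooth and projective. Then $H^i_\rig(X/\ekd)$ is non-singular if and only if there are a smooth projective $F$-variety $Y$ with good reduction, an integer $m$ and a surjection of $\pn$-modules
\[ H^{i+2m}_\rig(Y/\ekd)(m)\twoheadrightarrow H^i_\rig(X/\ekd).\]
The surjection can be chosen to be induced by an algebraic cycle on $Y\times X$.
\end{theorem}

\begin{proof}
Chiarellotto and Lazda \cite{CL18} prove that the Frobenius semisimplified Weil--Deligne representations on $H^i$ of a smooth proper $F$-variety are independent of the prime, $p$ included. Hence $H^i_\rig(X/\ekd)$ is non-singular if and only if $H^i(X_{\overline F},\Q_\ell)$ is unramified, and likewise for $Y$. If a surjection as stated exists, then its source is non-singular, and therefore so is its target.

Conversely, suppose that $H^i_\rig(X/\ekd)$ is non-singular. Theorem \ref{main1} provides $Y$, $m$ and a cycle $\Gamma$ inducing a surjection on crystalline cohomology, that is, on cohomology with coefficients in $\ek$. We have
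\[ H^*_\rig(-/\ekd)\otimes_{\ekd}\ek\cong H^*_\rig(-/\ek)\]
by \cite{LP16}, and the action of $\Gamma$ descends to $\ekd$ by Kedlaya's full faithfulness theorem \cite[Theorem 5.1]{Ked04}. The descended map is surjective because $\ekd\subset\ek$ is an extension of fields.
\end{proof}

\begin{thebibliography}{CLL19}

\bibitem[Abe18]{Abe18} T. Abe, \emph{Langlands correspondence for isocrystals and the existence of crystalline companions for curves}, J. Amer. Math. Soc. 31 (2018).

\bibitem[AC18]{AC18} T. Abe and D. Caro, \emph{Theory of weights in $p$-adic cohomology}, Amer. J. Math. 140 (2018).

\bibitem[AE19]{AE19} T. Abe and H. Esnault, \emph{A Lefschetz theorem for overconvergent isocrystals with Frobenius structure}, Ann. Sci. \'Ec. Norm. Sup\'er. 52 (2019).

\bibitem[AIK15]{AIK15} F. Andreatta, A. Iovita and M. Kim, \emph{A $p$-adic nonabelian criterion for good reduction of curves}, Duke Math. J. 164 (2015).

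\bibitem[Bei16]{Bei16} A. Beilinson, \emph{Constructible sheaves are holonomic}, Selecta Math. 22 (2016).

\bibitem[CL18]{CL18} B. Chiarellotto and C. Lazda, \emph{Around $\ell$-independence}, Compos. Math. 154 (2018); with corrigendum, arXiv:1608.03796.

\bibitem[CLL19]{CLL19} B. Chiarellotto, C. Lazda and C. Liedtke, \emph{A N\'eron--Ogg--Shafarevich criterion for K3 surfaces}, Proc. Lond. Math. Soc. 119 (2019).

\bibitem[dJ96]{dJ96} A. J. de Jong, \emph{Smoothness, semi-stability and alterations}, Publ. Math. IH\'ES 83 (1996).

\bibitem[dJ98]{dJ98} A. J. de Jong, \emph{Homomorphisms of Barsotti--Tate groups and crystals in positive characteristic}, Invent. Math. 134 (1998).

\bibitem[Del68]{Del68} P. Deligne, \emph{Th\'eor\`eme de Lefschetz et crit\`eres de d\'eg\'en\'erescence de suites spectrales}, Publ. Math. IH\'ES 35 (1968).

\bibitem[Del80]{Del80} P. Deligne, \emph{La conjecture de Weil II}, Publ. Math. IH\'ES 52 (1980).

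\bibitem[Dri12]{Dri12} V. Drinfeld, \emph{On a conjecture of Deligne}, Mosc. Math. J. 12 (2012).

\bibitem[Fri83]{Fri83} R. Friedman, \emph{A degenerating family of quintic surfaces with trivial monodromy}, Duke Math. J. 50 (1983).

\bibitem[GL96]{GL96} O. Gabber and F. Loeser, \emph{Faisceaux pervers $\ell$-adiques sur un tore}, Duke Math. J. 83 (1996).

\bibitem[Haa19]{Haa19} J. Haas, \emph{Lisse $1$-motives}, thesis, Universit\"at Regensburg, 2019.

\bibitem[IT14]{IT14} L. Illusie and M. Temkin, \emph{Expos\'e X. Gabber's modification theorem (log smooth case)}, Ast\'erisque 363--364 (2014).

\bibitem[Kat12]{Kat12} N. Katz, \emph{Convolution and equidistribution}, Ann. of Math. Stud. 180, Princeton, 2012.

\bibitem[KM74]{KM74} N. Katz and W. Messing, \emph{Some consequences of the Riemann hypothesis for varieties over finite fields}, Invent. Math. 23 (1974).

\bibitem[Ked00]{Ked00} K. Kedlaya, \emph{Descent theorems for overconvergent $F$-crystals}, thesis, MIT, 2000.

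\bibitem[Ked04]{Ked04} K. Kedlaya, \emph{Full faithfulness for overconvergent $F$-isocrystals}, in Geometric aspects of Dwork theory, de Gruyter, 2004.

\bibitem[LS18]{LS18} A. Langer and C. Simpson, \emph{Rank $3$ rigid representations of projective fundamental groups}, Compos. Math. 154 (2018).

\bibitem[Lau87]{Lau87} G. Laumon, \emph{Transformation de Fourier, constantes d'\'equations fonctionnelles et conjecture de Weil}, Publ. Math. IH\'ES 65 (1987).

\bibitem[LRS93]{LRS93} G. Laumon, M. Rapoport and U. Stuhler, \emph{$\cur D$-elliptic sheaves and the Langlands correspondence}, Invent. Math. 113 (1993).

\bibitem[Laz16]{Laz16} C. Lazda, \emph{Fundamental groups and good reduction criteria for curves over positive characteristic local fields}, arXiv preprint, 2016.

\bibitem[LP16]{LP16} C. Lazda and A. P\'al, \emph{Rigid cohomology over Laurent series fields}, Algebra and Applications 21, Springer, 2016.

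\bibitem[LM18]{LM18} C. Liedtke and Y. Matsumoto, \emph{Good reduction of K3 surfaces}, Compos. Math. 154 (2018).

\bibitem[Loe96]{Loe96} F. Loeser, \emph{Faisceaux pervers, transformation de Mellin et d\'eterminants}, M\'em. Soc. Math. Fr. 66 (1996).

\bibitem[Niz06]{Niz06} W. Nizio\l, \emph{Toric singularities: log-blow-ups and global resolutions}, J. Algebraic Geom. 15 (2006).

\bibitem[Oda95]{Oda95} T. Oda, \emph{A note on ramification of the Galois representation on the fundamental group of an algebraic curve II}, J. Number Theory 53 (1995).

\bibitem[Ogu84]{Ogu84} A. Ogus, \emph{$F$-isocrystals and de Rham cohomology II}, Duke Math. J. 51 (1984).

\bibitem[Pop86]{Pop86} D. Popescu, \emph{General N\'eron desingularization and approximation}, Nagoya Math. J. 104 (1986).

\bibitem[ST68]{ST68} J.-P. Serre and J. Tate, \emph{Good reduction of abelian varieties}, Ann. of Math. 88 (1968).

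\bibitem[Tem17]{Tem17} M. Temkin, \emph{Tame distillation and desingularization by $p$-alterations}, Ann. of Math. 186 (2017).

\bibitem[Wei08]{Wei08} R. Weissauer, \emph{Torelli's theorem from the topological point of view}, in Modular forms on Schiermonnikoog, Cambridge, 2008.

\end{thebibliography}

\end{document}
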